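\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}
\usepackage[utf8]{inputenc}

\title[Periodic Fatou components of dissipative automorphisms]{Periodic Fatou components of almost every dissipative polynomial automorphism of $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\Omega}
\newcommand{\sad}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
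\newtheorem{cor}[prop]{Corollary}

\begin{document}

\begin{abstract}
We prove that for every Jacobian of modulus less than $1$, and Lebesgue almost every complex H\'enon map with this Jacobian, each periodic Fatou component is the basin of a sink or of a Herman ring.
\end{abstract}

\maketitle

\section{Introduction and results}

Consider a polynomial automorphism $f$ of $\cd$ with positive entropy. In suitable coordinates \cite{fm} it is a composition of H\'enon maps
$$f=h_l\circ\cdots\circ h_1,\qquad h_j(x,y)=(P_j(x)-b_jy,\,x),\qquad d_j=\deg P_j\geq 2,$$
of degree $d=\prod d_j$ and Jacobian $\jac(f)=\prod b_j$. All our maps are dissipative: $\abs{\jac(f)}<1$. As usual $K^\pm$ are the sets of points with bounded forward and backward orbit, $K=K^+\cap K^-$ and $J^\pm=\partial K^\pm$. Since $K^-$ has no interior, the Julia set $J=J^+\cap J^-$ equals $J^+\cap K$. By a Fatou component we mean a component of the interior of $K^+$.

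A basic problem is to classify the periodic Fatou components. Such a component is \emph{recurrent} if some orbit accumulates inside it. Bedford and Smillie \cite[\S 5]{bs2} showed that a recurrent component is the basin of a sink, of a Siegel disk or of a Herman ring (rings do occur, see \cite{krikorian}). The non-recurrent case has been open for a long time, see \cite[Problem 10.2.2]{list} and \cite[Question 5]{bedford}. One expects only semi-parabolic basins. The difficulty is that orbits might oscillate forever between fixed points and holomorphic curves lying in $J$. Lyubich and Peters \cite{lp} excluded this when $\abs{\jac(f)}<d^{-2}$. Their proof relies on Wiman's theorem on subharmonic functions of order less than $1/2$, which does not apply to larger Jacobians.

\medskip

Our main result gives the classification for almost every map, whatever its Jacobian. Let $f_c$ be the map obtained from $f$ by replacing each $P_j$ with $P_j+c$. It has the same Jacobian as $f$.

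\begin{thm}\label{thm:main}
Let $f$ be any dissipative composition of H\'enon maps. For Lebesgue almost every $c\in\cc$, every periodic Fatou component of $f_c$ is the basin of a sink or of a Herman ring.
\end{thm}

For instance this applies to $(x,y)\mapsto(x^2+c-by,x)$, for every $0<\abs b<1$ and almost every $c$. Having a non-recurrent periodic component, or a neutral cycle, is a Borel condition on the coefficients, so Fubini's theorem gives:

\begin{cor}
Fix $d_1,\ldots,d_l$. The conclusion of the theorem holds for almost every dissipative composition with these degrees, and for almost every one with a prescribed Jacobian.
\end{cor}

We do not prove that the classification is valid for \emph{every} parameter. What remains of the question is confined to a set which has zero area in each family $(f_c)$.

\medskip

Theorem \ref{thm:main} comes from a more precise statement about invariant curves. Let $S_w=\{t\in\cc,\ \abs{\im t}<w\}$. A \emph{strip} of width $w$ for $f$ is a holomorphic map $\ga:S_w\to K^+$ such that
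$$\ga(t+1)=f(\ga(t)).$$

\begin{thm}\label{thm:precised}
Let $f$ be as above. For almost every $c$ and every $k\geq1$, every strip for $f_c^k$ which meets $J^+$ is contained in the stable manifold of a saddle point.
\end{thm}

The starting point is Dujardin's ergodic closing lemma \cite{dujardin}. Its key step is that a curve in $J$ cannot carry any part of a non-atomic invariant measure. This forces a strip in $J$ to accumulate on saddle points, but it allows the strip to come back with frequency zero, like the separatrices of a Cherry flow. We prove a closing lemma for such returns (Proposition \ref{prop:closing}). It shows that an unstable manifold must then pass exponentially close to a stable manifold along a whole strip, at every time scale. We then study the radius $R(n)$ of the disk of parameters on which this picture survives up to time $n$. The variation of the multipliers gives $R(n)\lesssim n^{-1/2}$. On the other hand, at a typical parameter $R(n)$ decays more slowly than any power of $n$.

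\medskip

\noindent{\bf Sources.} The proof of Lemma \ref{lem:limit} uses the Fatou disk argument of \cite{dujardin}. The study of non-recurrent components through their limit maps is taken from \cite{lp}, and closing by area contraction is in the spirit of \cite{cp}. The role of the multipliers in Proposition \ref{prop:upper} is that of the Palis modulus of a saddle connection \cite{palis}. The chain argument in \S\ref{subs:crossing} is modelled on Domar's proof of the $\log\log$ theorem \cite{domar}.

\section{Proofs}

In \S\S\ref{subs:prelim}--\ref{subs:closing} we work with a single dissipative map $f$, of Jacobian $b$, all of whose periodic points are sinks or saddles. The parameter appears in \S\ref{subs:typical}. The letters $C$ and $\kappa$ stand for large and small positive constants which may change from line to line, and $\lesssim$, $\asymp$ denote inequalities up to such constants.

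\subsection{Preliminaries}\label{subs:prelim}

Let $\sad$ be the finite set of saddle fixed points. The multipliers of $p\in\sad$ are denoted by $\la_p$ and $\mu_p$, with $\abs{\mu_p}<1<\abs{\la_p}$ and $\la_p\mu_p=b$. Near $p$ we use coordinates in which
$$f(x,y)=\big(\la_px(1+O(y)),\ \mu_py(1+O(x))\big).$$
As long as an orbit $(x_m,y_m)$ stays in a bidisk of small radius $\rho$, we have
\begin{equation}\label{eq:local}
x_m=\la_p^mx_0e^{O(\rho)},\qquad y_m=\mu_p^my_0e^{O(\rho)}.
\end{equation}
The map $x\mapsto(x,0)$ extends to the linearizing parametrization $\psi_p:\cc\to W^u(p)$.

\begin{lem}\label{lem:basic}
Let $V$ be a connected complex manifold, $\phi:V\to K$ a holomorphic map, and $p,q$ saddle periodic points.
\begin{enumerate}[(i)]
\item If $p\in\phi(V)$, then $\phi$ is constant.
\item If $\phi(V)$ meets $W^u(p)$ or $W^s(p)$, then it is contained in it. For $W^s(p)$ it is enough that $\phi(V)\subset K^+$.
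\item If $\phi(V)\subset W^u(p)\cap W^s(q)$, then $\phi$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $p$ is fixed. If $\phi(v)=p$, the lowest order term of $x\circ f^n\circ\phi$ at $v$ is $\la_p^n$ times that of $x\circ\phi$. The maps $f^n\circ\phi$ are uniformly bounded, so $x\circ\phi=0$ near $v$. Likewise $y\circ\phi=0$, which proves (i). For (ii), apply (i) to the limits of $f^{-n}\circ\phi$ or $f^n\circ\phi$. If $W^u(p)$ and $W^s(q)$ share a disk, gluing them along their common germs gives a Riemann surface which contains $\cc$ and has a non-constant map to $\cd$. This surface must be $\cc$, so $W^u(p)=W^s(q)\subset K$, contrary to Liouville's theorem.
\end{proof}

If $\ga$ is a strip, its translates $\ga(\cdot+n)$, $n\geq0$, form a normal family. Their cluster values are strips in $K$, which we call the \emph{forward limits} of $\ga$. A strip in $K$ also has \emph{backward limits}. We will use the following result \cite[Prop. 2.4]{dujardin}: \emph{a non-atomic invariant measure supported on $J$ gives no mass to any local analytic curve.}

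\begin{lem}\label{lem:limit}
Let $\ga$ be a strip whose forward limits meet $J^+$, and which is not contained in the stable manifold of a point of $\sad$. Then some forward limit of $\ga$ is a non-constant strip in $W^u(p)$, for some $p\in\sad$. The same holds for some backward limit, if $\ga$ lies in $K$, meets $J^+$, and is not contained in the unstable manifold of a point of $\sad$.
\end{lem}

\begin{proof}
We first show that some limit is constant. Assume the contrary. Choose a limit $\ga_0$ and $t_0$ with $\ga_0(t_0)\in J$, and let $\mathcal M$ be the closure of the integer translates of $\ga_0$. Pushing forward an ergodic measure on $\mathcal M$ by evaluation at $t_0$, we get an ergodic measure $\nu$ on $J$. It does not live on a saddle cycle, by Lemma \ref{lem:basic}(i), so it is non-atomic. It therefore has exactly one negative exponent, and there is a compact Pesin block of positive measure on which the local stable disks vary continuously and are uniformly contracted.

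Take $\sigma\in\mathcal M$ such that $z=\sigma(t_0)$ is in the support of the restriction of $\nu$ to this block, and a small closed disk $D$ about $t_0$. As $\mathcal M$ contains no constant, no open piece of $\sigma$ shrinks under iteration. So the intersection of $\sigma$ with $W^s_{\rm loc}(z)$ at $t_0$ is isolated, and $\sigma(D)$ meets $W^s_{\rm loc}(z')$ for all $z'$ in a set $A$ of positive measure. If $\sigma(\cdot+n_k)\to\sigma_\infty$, the sets $f^{n_k}(A)$ accumulate only on $\sigma_\infty(D)$. Thus $\nu(\sigma_\infty(D))\geq\nu(A)>0$, which contradicts the result just quoted.

A constant limit is a fixed point in $J^+$, that is, a point $p\in\sad$. By Lemma \ref{lem:basic}(ii) the orbit $\ga(n)$ does not converge to $p$ in the direction of time considered. So it makes arbitrarily long finite visits to a small neighborhood of $p$, and accumulates on $W^u_{\rm loc}(p)\setminus\{p\}$. A corresponding limit is non-constant, and lies in $W^u(p)$ by Lemma \ref{lem:basic}(ii).
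\end{proof}

A \emph{sector} at $p\in\sad$ is a component $\Sigma$ of the interior of $\psi_p^{-1}(K^+)$ such that $\la_p\Sigma=\Sigma$. It does not contain $0$, and it is simply connected by the maximum principle. So it projects to an essential annulus in the torus $\tor_p=\cc^*/\la_p^\zz$. Distinct sectors give disjoint annuli. These are therefore homotopic, and the sum of their moduli is finite. Hence each sector has a width $w(\Sigma)<\infty$ and a conformal parametrization $\xi:S_{w(\Sigma)}\to\Sigma$ with $\xi(t+1)=\la_p\xi(t)$, and only finitely many sectors are wider than a given positive number.

A non-constant strip of width $w$ in $W^u(p)$ takes its values in $\psi_p(\Sigma)$ for some sector $\Sigma$. By the Schwarz lemma $w\leq w(\Sigma)$, and in case of equality the strip is a real translate of $\psi_p\circ\xi$.

\subsection{Separatrices}\label{subs:sep}

Assume from now on that $\psi_p(\Sigma)$ meets $J^+$ for some sector. Our goal is to show that this does not happen at a typical parameter. Let $w$ be the largest width of such a sector. Those of width $w$ give finitely many strips $\ga_i=\psi_p\circ\xi_i$, $i\in I$, which we call the \emph{separatrices}. Fix $w_1<w_2<w_3<w$ such that each $\ga_i(S_{w_1})$ meets $J^+$.

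Let $\X$ be the closure of the set of real translates of the separatrices. It is a compact set of strips of width $w$ in $K$, all of which meet $J^+$. By maximality of $w$, a non-constant element of $\X$ in an unstable manifold is a real translate of a separatrix. By Lemmas \ref{lem:basic}(iii) and \ref{lem:limit}, every non-constant $\ga\in\X$ has such a translate among its forward or backward limits. A zero of $\ga'$ would be inherited by all these limits. So \emph{the non-constant elements of $\X$ are immersions}.

Let $B_p=\{\abs x,\abs y\leq\rho\}$, and normalize each $\ga_i$ so that $\ga_i(m)$ is in the box of its saddle for all integers $m\leq 0$. A \emph{passage} of $\ga_i$ near $p$ is a maximal finite interval of integers $[a,e]$ on which $\ga_i(m)\in B_p$. Its length is $M=e-a$. Put
$$s_i(m)=\dist(\ga_i(m),\sad).$$
By \eqref{eq:local}, during a passage the coordinates of $\ga_i(m)$ satisfy
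\begin{equation}\label{eq:passage}
\abs x\asymp\abs{\la_p}^{m-e},\qquad\abs y\asymp\abs{\mu_p}^{m-a},\qquad s_i(m)\asymp\abs x+\abs y .
\end{equation}
We claim that if $\rho$ is small, then for $m\geq0$ and bounded $t$ with $\abs{\im t}\leq w_2$,
\begin{equation}\label{eq:geometry}
\abs{\ga_i'(m+t)}\asymp\dist(\ga_i(m+t),\sad)\asymp s_i(m).
\end{equation}
It is enough to consider $\abs{\re t}\leq1$. Outside long passages the claim follows from compactness and the immersion property. The non-constant elements of $\X$ in $W^u(p)$ or $W^s(p)$ form a compact family of immersions, up to translation. So on them $\abs{x'/x}$, respectively $\abs{y'/y}$, is bounded above and below for $\abs{\im t}\leq w_3$, independently of $\rho$. During a long passage $\ga_i(m+\cdot)$ is close to such an element or to $p$, so its coordinates are $O(\rho)$ for $\abs{\re t}\leq 2$, $\abs{\im t}\leq w_3$. By \eqref{eq:local} and the Cauchy estimates, the value of $x'/x$ at $m+t$ is within $O(\rho)$ of its value at $e+t$, and that of $y'/y$ is within $O(\rho)$ of its value at $a+t$. Thus $\abs{x'/x}\asymp\abs{y'/y}\asymp1$ throughout the passage, and \eqref{eq:geometry} follows.

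We fix such a $\rho$. It will be subject to one more smallness condition in \S\ref{subs:crossing}, and from now on constants may depend on it. At the end of a long passage, $\ga_i(e+\cdot)$ is close to a real translate of some separatrix $\ga_{i'}$. We say that the passage \emph{leads to} $i'$. More precisely,
\begin{equation}\label{eq:exit}
\ga_i(e)=(x,y),\qquad(x,0)=\ga_{i'}(t_0),\qquad\abs y\asymp\delta:=\abs{\mu_p}^M,
\end{equation}
where $t_0$ is bounded and $\im t_0\to0$ as $M\to\infty$.

\subsection{A closing lemma for separatrices}\label{subs:closing}

The next lemma says how long a point near a strip follows it. Its constants are uniform under small perturbations of $f$.

\begin{lem}\label{lem:tube}
Let $\ga$ satisfy $\ga(t+1)=f(\ga(t))$. Assume that on a disk of fixed radius about $t_0+m$, $0\leq m\leq N$, it is holomorphic and bounded, with $\abs{\ga'}\asymp s(m)$, where $s(0)\asymp1$ and $s(m+1)\asymp s(m)$. There is $\e_0>0$, depending only on the implied constants, with the following property. If $\abs{z-\ga(t_0)}\lesssim\delta$ and
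$$\Theta:=\delta\sum_{m=0}^N\frac{\abs b^m}{s(m)^2}\leq2\e_0,$$
then for $m\leq N$ we have $f^m(z)=\ga(t_m)+v_m$, where $v_m$ is orthogonal to $\ga'(t_m)$,
$$\abs{t_m-t_0-m}\lesssim\Theta\quad\text{and}\quad\abs{v_m}\asymp\abs{v_0}\frac{\abs b^m}{s(m)}\lesssim\Theta s(m).$$
\end{lem}

\begin{proof}
We argue by induction, obtaining $t_m$ by orthogonal projection. Since $\abs{\ga''}\lesssim s(m)$, the projection exists as long as $\abs{v_m}\ll s(m)$. The shift $\tau=t_{m+1}-t_m-1$ is $O(\abs{v_m}/s(m))$, and
$$v_{m+1}=Df_{\ga(t_m)}v_m-\tau\ga'(t_m+1)+O\big(\abs{v_m}^2/s(m)\big).$$
Put $A_m=\det(\ga'(t_m),v_m)$, so that $\abs{A_m}\asymp s(m)\abs{v_m}$. As $Df$ sends $\ga'(t_m)$ to $\ga'(t_m+1)$,
$$A_{m+1}=bA_m+O(\abs{v_m}^2)=bA_m\big(1+O(\abs{A_m}/s(m)^2)\big).$$
While $\abs{A_m}\leq2\abs b^m\abs{A_0}$, both the relative errors and the shifts have sum $O(\Theta)$. So the induction goes through if $\e_0$ is small.
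\end{proof}

Apply this at a point where $\ga_i$ meets $J^+$. No neighborhood of this point is contained in $K^+$, so
\begin{equation}\label{eq:div}
\sum_{m\geq0}\frac{\abs b^m}{s_i(m)^2}=\infty\qquad\text{for every }i\in I.
\end{equation}
In particular the function $\varphi_i(m)=\abs b^{m/2}/s_i(m)^2$ is unbounded.

For a long passage $[a,e]$ of $\ga_i$ leading to $i'$, with $\delta$ as in \eqref{eq:exit}, put
$$\Theta(N)=\delta\sum_{m=0}^N\frac{\abs b^m}{s_{i'}(m)^2}.$$
We say that the passage is \emph{$N$-shadowed} if $\Theta(N)\leq\e_0$. After reducing $\e_0$, Lemma \ref{lem:tube} and \eqref{eq:geometry} give
\begin{equation}\label{eq:copy}
\Theta(N)\leq2\e_0\quad\Longrightarrow\quad s_i(e+m)\asymp s_{i'}(m)\ \text{ for }0\leq m\leq N+1.
\end{equation}

\begin{lem}\label{lem:record}
Let $m_0$ belong to a passage $[a,e]$ of $\ga_i$, with $s_i(m_0)$ small enough. If $\varphi_i(m)\leq\varphi_i(m_0)$ for $e<m\leq e+N$, then $\Theta(N)\lesssim s_i(m_0)^\kappa$.
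\end{lem}

\begin{proof}
By \eqref{eq:passage}, $s_i(m_0)^2\gtrsim\abs{xy}\asymp\delta\abs b^{m_0-e}$. Hence $\delta\abs b^m/s_i(e+m)^2\lesssim\abs b^{(e+m-m_0)/2}$ for $m\leq N$. The sum of these terms is $O(\abs b^{(e-m_0)/2})$, which is $O(s_i(m_0)^\kappa)$ because $\abs{\la_p}^{m_0-e}\lesssim s_i(m_0)$. By \eqref{eq:copy} and induction on $N$, we can replace $s_i(e+m)$ with $s_{i'}(m)$ in this sum.
\end{proof}

Here is the closing lemma. A cycle of separatrices which follow each other for long enough would do so forever, and would lie in the Fatou set.

\begin{prop}\label{prop:closing}
There are constants $M_0$ and $C_1$ for which the following is impossible: for some $n$ and some non-empty $I'\subset I$, each $\ga_i$ with $i\in I'$ has a $C_1n$-shadowed passage of length at least $M_0$, which ends at a time $e_i\leq n$ and leads to an element of $I'$.
\end{prop}

\begin{proof}
We show by induction on $N\geq C_1n$ that all these passages satisfy $\Theta(N)\leq2\e_0$. This contradicts \eqref{eq:div}. If it holds for $N$, then $s_i(m)\geq C^{-1}s_{i'}(m-e_i)$ for $e_i\leq m\leq N+1$, by \eqref{eq:copy}. Also $s_i(m)\geq e^{-Cn}$ for $m\leq n$. Since $e_i\geq M_0$, we get $s_i(m)\geq e^{-Cn}C^{-m/M_0}$ for $i\in I'$ and $m\leq N+1$. If $M_0$ is large, the terms of $\Theta(N+1)$ with $m>C_1n$ are thus at most $e^{2Cn}\abs b^{m/2}$. Their sum is less than $\e_0$ if $C_1$ is large.
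\end{proof}

\begin{prop}\label{prop:scales}
There are $\kappa>0$ and $C_2$ such that for every large $n$:
\begin{enumerate}[(i)]
\item for every $i$ there is $m\in[0,n]$ with $s_i(m)\leq e^{-\kappa n}$, and $m$ lies in a passage of length at least $\kappa n$;
\item some separatrix has a passage of length at least $\kappa n$ which ends before $n$;
\item some separatrix has a passage of length at least $\kappa n$ which ends before $C_2n$ and is not $C_2n$-shadowed.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By \eqref{eq:passage} the second assertion follows from the first, after reducing $\kappa$. Suppose that $s_i\gtrsim e^{-\e n}$ on $[0,N]$, where $n/2\leq N\leq n$ and $\e$ is small. Let $m_0$ maximize $\varphi_i$ on $[0,N]$. The maximum is large, so $s_i(m_0)$ is small and $m_0\lesssim\e n$. By \eqref{eq:passage} and the lower bound on $s_i$, the passage containing $m_0$ ends at a time $e\lesssim\e n$. It is $(N-e)$-shadowed by Lemma \ref{lem:record}, so $s_{i'}\gtrsim e^{-\e n}$ on $[0,N-e]$. Starting from $N=n$ and repeating this $\abs I$ times, we find a cycle of long $n/2$-shadowed passages ending before $C\e n$. For small $\e$ this contradicts Proposition \ref{prop:closing}.

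\smallskip

(ii) Fix a small $\e$. By (i), each $\ga_i$ has a passage $[a_i,e_i]$ with $a_i\leq\e n$ and length at least $\kappa\e n$. It suffices to show that one of them ends before $n$. Suppose that this fails along a sequence of values of $n$. Call $\abs{x(\ga_i(a))}\asymp\abs{\la_p}^{-M}$ the \emph{offset} of a passage, and let $X$ be the largest offset of the $[a_i,e_i]$. Then $X\leq e^{-\kappa' n}$, with $\kappa'>0$ independent of $\e$. Extracting a subsequence, we may assume that $X$ is attained for the index $1$, and that $\ga_1(a_1+\cdot)$ converges to a non-constant strip $\sigma$ in a stable manifold.

Since $\abs{\la_p\mu_p}<1$, a passage with offset $O(X)$ has $\delta=O(X^{1+\kappa})$. If $\e$ is small, $X^{1+\kappa}e^{C\e n}=o(X)$. So after such a passage the orbit stays within $o(X)$ of $\ga_{i'}(t_0+m)$ until $m=a_{i'}+O(1)$. It then begins a new passage, which we say has \emph{type} $i'$. The new offset is $O(X)$ with a fixed constant, and it is $\asymp X$ if $i'=1$. By induction, every passage of $\ga_1$ after $e_1$ which is longer than $2\e n$ has a type.

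Fix a large $n$ in the sequence. A much later term of the sequence provides a passage of $\ga_1$ whose first point is close to $\sigma(0)$ and whose offset is much smaller than $X$. Its type $i$ is not $1$. So $\ga_i(a_i+t)$ is close to $\sigma(0)$ for some bounded, almost real $t$. As $y\circ\sigma$ is open, there is $t'$ near $0$ such that $\ga_1(a_1+t')$ has the same $y$-coordinate as $\ga_i(a_i+t)$. These two points are at distance $O(X)$. Iterate them backward $\e n+O(1)$ times. We get two points on local unstable manifolds, at distance at least $e^{-C\e n}$ from $\sad$ and at most $Xe^{C\e n}$ from each other. So they belong to the same $W^u_{\rm loc}(p)$, and their images in $\tor_p$ are arbitrarily close. But these images approach the core curves of two disjoint annuli, a contradiction.

\smallskip

(iii) Suppose that all passages of length at least $\kappa n$ ending before $C_2n$ are $C_2n$-shadowed. Take one which ends before $n_1$, where $n\leq n_1\ll C_2n$, and leads to $i'$. Then
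$$s_{i'}(m)^2\geq e^{-Cn_1}\abs b^m\qquad\text{for }m\leq C_2n.$$
By (i), $\ga_{i'}$ has a passage $[a,e]$, near $q$ say, with $a\leq n$ and length at least $\kappa n$. Let $M'=\min(e,C_2n)-a$, and choose $m\in[a,a+M']$ with $\abs{\mu_q}^{m-a}\asymp\abs{\la_q}^{m-a-M'}$. By \eqref{eq:passage}, $s_{i'}(m)^2\lesssim\abs b^{m-a}\abs{\la_q}^{-M'}$. Hence $M'\lesssim n_1$, so this passage ends before $Cn_1$. We start from the passage given by (ii) and repeat this $\abs I$ times. If $C_2$ is large we again contradict Proposition \ref{prop:closing}.
\end{proof}

\subsection{Typical parameters}\label{subs:typical}

Fix $k\geq1$. From now on we write $f_c$ for $f_c^k$, and $b$ for its Jacobian.

A fixed point corresponds to a periodic solution of $x_{m+1}+b_mx_{m-1}=P_m(x_m)+c$. As $c\to\infty$, looking at the largest $\abs{x_m}$ gives $x_m=O(\abs c^{1/2})$. So $P_m(x_m)\sim-c$, and $\abs{P_m'(x_m)}$ is equivalent to $\abs c^{1-1/d_m}$ times a constant depending only on $P_m$. The trace of the differential is equivalent to $\prod P_m'(x_m)$. Therefore there is a function $L(c)\to\infty$ such that the multipliers of every fixed point satisfy
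\begin{equation}\label{eq:infinity}
\log\abs\la=L(c)+o(1),\qquad\log\abs\mu=\log\abs b-L(c)+o(1).
\end{equation}
The multipliers are algebraic functions of $c$, and by \eqref{eq:infinity} no branch is constant. This holds for all $k$, so almost every parameter $c_0$ satisfies:

\begin{itemize}
\item[(T1)] all periodic points of $f_{c_0}$ are sinks or saddles.
\end{itemize}

Cover these parameters by countably many disks $\Lambda$ on which the saddle fixed points, their local coordinates and the maps $\psi_{p,c}$ depend holomorphically on $c$. Almost every $c_0\in\Lambda$ also satisfies:

\begin{itemize}
\item[(T2)] if $p,q\in\sad$, $\alpha_1>0$ and $\alpha_2,\alpha_3\geq0$, then $\alpha_1\log\abs{\mu_p}+\alpha_2\log\abs b+\alpha_3\log\abs{\la_q}$ does not vanish at $c_0$ together with its gradient.
\end{itemize}

Indeed, outside the zeros of $\la_q'$, the vanishing of the gradient means that the meromorphic function $(\mu_p'/\mu_p)/(\la_q'/\la_q)$ takes the real value $-\alpha$, where $\alpha=\alpha_3/\alpha_1$. This function is real only on a null set, unless it is constant. In that case $\log\abs{\mu_p}+\alpha\log\abs{\la_q}$ is constant. Continuing this identity analytically to large $c$ and using \eqref{eq:infinity}, we find that $\alpha=1$ and that the constant is $\log\abs b$. The function in (T2) then equals $(\alpha_1+\alpha_2)\log\abs b\neq0$.

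\medskip

The last condition is a quantitative form of the density theorem. Given a bounded measurable set $E\subset\cc$, let $\mathbb E_j$ be the conditional expectation of $\mathbf 1_E$ on the dyadic squares of side $2^{-j}$. For $\e>0$ and $j\geq2$ put
$$V_j^\e=\Big\{\max_{j\leq j'\leq j+3\log_2j}\abs{\mathbb E_{j'}-\mathbb E_j}>\e\Big\},\qquad
\theta_j^\e(c)=4^j\,{\rm area}\big(V_j^\e\cap D(c,2^{2-j})\big).$$
By Fubini's theorem and Doob's inequality,
$$\int\theta_j^\e\lesssim{\rm area}(V_j^\e)\lesssim\e^{-2}\sum_{j<j'\leq j+3\log_2j}\Vert\mathbb E_{j'}-\mathbb E_{j'-1}\Vert_{L^2}^2.$$
Each $j'$ occurs for $O(\log j')$ values of $j$, and the squares of the martingale differences are summable. So for almost every $c$,
\begin{equation}\label{eq:square}
\sum_j\frac{\theta_j^\e(c)}{\log j}<\infty\qquad\text{for every }\e>0.
\end{equation}
For a family $Q=(Q_p)_{p\in\sad}$ of finite unions of closed rational disks, let
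$$E_Q=\{c\in\Lambda,\ \psi_{p,c}(Q_p)\subset K_c^+\text{ for all }p\in\sad\}.$$
There are countably many such sets, so almost every $c_0$ satisfies:

\begin{itemize}
\item[(T3)] whenever $c_0\in E_Q$, it is a density point of $E_Q$, and \eqref{eq:square} holds at $c_0$ for $E=E_Q$.
\end{itemize}

We call $c_0$ \emph{typical} if (T1), (T2) and (T3) hold.

\subsection{Moving the separatrices}\label{subs:moving}

Let $c_0$ be typical, and assume that $f=f_{c_0}$ has separatrices $\ga_i=\psi_p\circ\xi_i$. For $c$ near $c_0$ and $t\in S_w$ put
$$\ga_{i,c}(t)=\psi_{p,c}\big((\la_p(c)/\la_p(c_0))^t\,\xi_i(t)\big).$$
Then $\ga_{i,c}(t+1)=f_c(\ga_{i,c}(t))$. For every compact $T\subset S_w$ there is $Q$ such that
\begin{equation}\label{eq:EQ}
c_0\in E_Q,\quad\text{and}\quad\ga_{i,c}(T+\zz)\subset K_c\ \text{ for all $i$ and all $c\in E_Q$ close to $c_0$.}
\end{equation}
Fix a closed ball $\mathbb B$ containing a neighborhood of $K$ and of the local charts. Say that $\ga_i$ is \emph{$(r,n)$-bounded} if
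$$\ga_{i,c}(t)\in\mathbb B\quad\text{for}\quad\abs{c-c_0}<r,\quad0\leq\re t\leq n,\quad\abs{\im t}\leq w_1 .$$
For real $n\geq1$ let $R(n)>0$ be the largest $r$, up to some small fixed radius, such that all separatrices are $(r,n)$-bounded.

The maximality of $w$ implies that separatrices which remain bounded hardly move.

\begin{lem}\label{lem:rigid}
Fix $\eta>0$ and $A>0$. If $\ga_i$ is $(r,n)$-bounded, then
$$\ga_{i,c}(t)-\ga_i(t)=o(1)\quad\text{for}\quad\abs{c-c_0}\leq(1-\eta)r,\quad-A\leq\re t\leq n+A,\quad\abs{\im t}\leq w_3,$$
as $r\to0$, uniformly in $n$.
\end{lem}

\begin{proof}
Take sequences $r\to0$, $n$, and integers $m\in[0,n]$, and consider the maps
$$(\zeta,t)\longmapsto\ga_{i,c_0+r\zeta}(m+t)$$
on $\dd\times S_w$. We must show that they form a normal family whose limits do not depend on $\zeta$.

Let $T\Subset S_w$ be an open rectangle about $0$, and $z:T\to\dd$ a conformal coordinate vanishing at $0$. Expand our maps as $\sum a_l(\zeta)z^l$. They are uniformly bounded near $z=0$, so $\abs{a_l}\leq C^{l+1}$ on $\dd$. By \eqref{eq:EQ} and (T3), $\abs{a_l}\leq C$ for all $l$ outside a subset of $\dd$ whose area tends to $0$. Since $\log\abs{a_l}$ is subharmonic, $\abs{a_l}\leq C^{1+o(1)l}$ on compact subsets of $\dd$. This gives normality. Any limit $\Gamma$ takes its values in $K$, satisfies $\Gamma(\zeta,t+1)=f(\Gamma(\zeta,t))$, and has $\Gamma(0,\cdot)\in\X$.

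If $\Gamma(0,\cdot)$ is constant, so is $\Gamma$, by Lemma \ref{lem:basic}(i). Otherwise some integer translates of $\Gamma$ converge to a map $\Gamma_\infty$ such that $\Gamma_\infty(0,\cdot)$ is a translate of a separatrix $\ga_{i'}$. By Lemma \ref{lem:basic}(ii), $\Gamma_\infty$ takes its values in the corresponding unstable manifold. Being an open map into it, it takes them in the same sector. By the Schwarz lemma $\Gamma_\infty(\zeta,t)=\ga_{i'}(t+\tau(\zeta))$ with $\tau$ real and holomorphic, hence constant.

The Jacobian determinant of $\Gamma$ is multiplied by $b$ when $t$ increases by $1$. It stays bounded as $\re t\to-\infty$, so it vanishes. Thus $\partial_\zeta\Gamma=\sigma\,\partial_t\Gamma$ near $(0,0)$, for some holomorphic function $\sigma$. This identity holds, with the same $\sigma$, for all integer translates of $\Gamma$, and hence for $\Gamma_\infty$. So $\sigma=0$.
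\end{proof}

The proofs of \eqref{eq:passage}, \eqref{eq:geometry} and \eqref{eq:exit} only used \eqref{eq:local} and closeness to elements of $\X$. So in the situation of Lemma \ref{lem:rigid} these estimates hold for $\ga_{i,c}$, with the passages of $\ga_i$ and the multipliers of $f_c$, up to any time $N\leq n$ such that $s_i(N)\asymp1$. In particular, Lemma \ref{lem:tube} applies to $\ga_{i,c}$ up to such a time, with
\begin{equation}\label{eq:sc}
s(m)=s_i(m)\,e^{O(1+m\abs{c-c_0})}.
\end{equation}

\begin{prop}\label{prop:upper}
$R(n)\lesssim n^{-1/2}$.
\end{prop}

\begin{proof}
Let $C_3\gg C_2$, and suppose that $R(C_3n)\geq n^{-1/2}$ along a sequence $n\to\infty$. Take the passage $[a,e]$ of Proposition \ref{prop:scales}(iii). Say it is a passage of $\ga_i$ near $p$, of length $M\geq\kappa n$, leading to $i'$. For $m\leq C_2n$ put $h(m)=\log(\delta\abs b^m/s_{i'}(m)^2)$. As the passage is not shadowed, $\max h\geq-O(\log n)$.

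The inequality $h(m)\geq\frac12\log\delta$ can only hold in passages of $\ga_{i'}$ of length $\gtrsim n$, and there are boundedly many of those. Along a subsequence, the maximum of $h/\sqrt n$ on each of them converges in $[-\infty,\infty]$. Let $[a',e']$ be the first for which the limit is non-negative, and let $q$ be its saddle. Then $h\leq-\e\sqrt n$ on $[0,a']$, for some $\e>0$. On $[a',e']$ we have $s_{i'}(m)^2\gtrsim\abs{\la_q}^{a'-e'}\abs b^{m-a'}$ by \eqref{eq:passage}, so
\begin{equation}\label{eq:critical}
\abs{\la_q}^{a'-e'}\leq\delta\abs b^{a'}e^{o(\sqrt n)}.
\end{equation}

Let $D$ be the disk of radius $\e'/\sqrt n$ about $c_0$, with $\e'$ small. By \eqref{eq:sc}, for $c\in D$ the sum $\Theta(a')$ computed for $f_c$ tends to $0$. Lemma \ref{lem:tube} then gives, for a suitable $m=a'+O(1)$, two points of $B_q$ related by
$$\ga_{i,c}(e+m)=\ga_{i',c}(t_m)+v_m,\qquad\abs{v_m}\asymp\Delta(c):=\abs{\mu_p(c)}^M\abs b^{a'}.$$
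Let $X_1(c)$ and $X_2(c)$ be their $x$-coordinates. The vector $v_m$ is orthogonal to $\ga_{i',c}$, which is almost tangent to $W^s(q)$ there. So $\abs{X_1(c)-X_2(c)}\asymp\Delta(c)$. Together with \eqref{eq:critical} this gives
$$\Delta(c_0)\lesssim\abs{X_1(c_0)}+\abs{X_2(c_0)}\leq\Delta(c_0)e^{o(\sqrt n)}.$$
Let $M'$ be the number of iterations during which both points stay in $B_q$ when $c=c_0$. Then $\abs{\la_q(c_0)}^{-M'}\asymp\abs{X_1(c_0)}+\abs{X_2(c_0)}$, and $M'\lesssim C_2n$. By Lemma \ref{lem:rigid}, for every $c\in D$ both points stay in a slightly larger box for $M'$ iterations. Hence
$$\Delta(c)\lesssim\abs{X_1(c)}+\abs{X_2(c)}\lesssim\abs{\la_q(c)}^{-M'}.$$
So the harmonic function
$$g=M\log\abs{\mu_p}+a'\log\abs b+M'\log\abs{\la_q}$$
is bounded above on $D$, and $g(c_0)\geq-o(\sqrt n)$. By Harnack's inequality $\nabla g(c_0)=o(n)$. A limit of $g/n$ contradicts (T2).
\end{proof}

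For a bound in the other direction we need to cross a long passage while losing little of the parameter disk. Call a set $\mathcal J$ of integers $j\geq2$ \emph{large} if $\sum_{j\notin\mathcal J}1/(j\log j)<\infty$. The following lemma is proved in \S\ref{subs:crossing}.

\begin{lem}\label{lem:crossing}
For every $\eta>0$ there are a large set $\mathcal J$ and a constant $M_1$ with the following property. Let $j\in\mathcal J$ and $2^{-j-2}\leq r\leq2^{-j}$. Let $[a,e]$ be a passage of $\ga_i$ of length at least $M_1$, and $N$ an integer with $a\leq N\leq\min(e,r^{-3})$. If $\ga_i$ is $(r,a)$-bounded, then it is $((1-\eta)r,N)$-bounded.
\end{lem}

\begin{prop}\label{prop:lower}
There is $\kappa_1>0$ such that for every $\eta\in(0,1/2)$ there are a large set $\mathcal J$ and a constant $n_0$ with the following property. If $j\in\mathcal J$, $2^{-j-1}\leq r\leq2^{-j}$, $n\geq n_0$ and $R(n)\geq r$, then $R((1+\kappa_1)n)\geq(1-\eta)r$.
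\end{prop}

\begin{proof}
Fix $i$, and choose $m_0\leq n$ with $s_i(m_0)\leq e^{-\kappa n}$. Given $m_l$, lying in the passage $[a_l,e_l]$, let $m_{l+1}$ be the first integer after $e_l$ at which $\varphi_i$ exceeds $\varphi_i(m_l)$. The numbers $s_i(m_l)$ decrease. So all these passages have length at least $3\kappa_1n$, for some fixed $\kappa_1\in(0,1/2)$.

If some integer between $(1+\kappa_1)n$ and $(1+2\kappa_1)n$ lies in no passage, call it $N$. Otherwise let $N=\lceil(1+\kappa_1)n\rceil$. In that case $N$ lies in a passage of length at least $\kappa_1n-2$, which we add to our list. Now $[0,N]$ is divided into the interval $[0,a_0]$ and a bounded number of intervals of two kinds:
\begin{itemize}
\item passages from the list, the last one possibly truncated at $N$;
\item intervals $[e_l,N']$ with $s_i(N')\asymp1$, $N'-e_l\leq n$, and $\varphi_i\leq\varphi_i(m_l)$ on $(e_l,N']$.
\end{itemize}
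We know that $\ga_i$ is $(r,a_0)$-bounded. It suffices to show that boundedness extends across each interval at the cost of a factor $1-\eta'$ in the radius, with $\eta'$ as small as we wish. For the first kind this is Lemma \ref{lem:crossing}, since $N\leq2n\lesssim r^{-2}$ by Proposition \ref{prop:upper}.

For the second kind, let the passage $[a_l,e_l]$ have length $M$ and lead to $i'$. By Lemma \ref{lem:record}, $\Theta(N'-e_l)\leq e^{-\kappa n}$, and by \eqref{eq:copy}, $s_{i'}(N'-e_l)\asymp1$. Shrink the radius by the factor $1-\eta'$. By Lemma \ref{lem:rigid}, for $0\leq\re t\leq1$ and $\abs{\im t}\leq w_1$ the point $\ga_{i,c}(e_l+t)$ is within $O(\abs{\mu_p(c)}^M)$ of some $\ga_{i',c}(t_0)$, with $t_0$ bounded and $\abs{\im t_0}\leq(w_1+w_2)/2$. Since $\ga_{i'}$ is $(r,n)$-bounded, we can use \eqref{eq:sc}. The corresponding sum for $f_c$ is $O(e^{-\kappa n+O(rn)})$, which is small when $j$ and $n$ are large. By Lemma \ref{lem:tube} the orbit follows $\ga_{i',c}$, and so stays in $\mathbb B$, up to time $N'$.
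\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:precised}]
Let $c_0$ be typical. Suppose that some strip meets $J^+$ and is not contained in the stable manifold of a saddle. By Lemma \ref{lem:limit} some sector meets $J^+$, so \S\ref{subs:moving} applies.

Let $N_j$ be the largest $n$ such that $R(n)\geq2^{-j}$. This sequence is non-decreasing and tends to infinity, and $N_j\lesssim4^j$ by Proposition \ref{prop:upper}. Take $\eta=1/(2A)$, where $A$ is a large integer, so that $(1-\eta)^A\geq1/2$. Applying Proposition \ref{prop:lower} $A$ times, we get
$$N_{j+1}\geq(1+\kappa_1)^AN_j\qquad\text{for all large }j\in\mathcal J.$$
So the upper density of $\mathcal J$ is at most $\log4/(A\log(1+\kappa_1))$, which is less than $1/2$ if $A$ is large. The complement of $\mathcal J$ then has positive lower density, and $\sum_{j\notin\mathcal J}1/(j\log j)$ diverges. This is a contradiction.
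\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c$ satisfy (T1) and the conclusion of Theorem \ref{thm:precised}. Suppose that $\om$ is a non-recurrent component invariant under $f=f_c^k$. All limit maps of the iterates send $\om$ into $\partial\om\subset J^+$. So $f$ acts freely and properly discontinuously on $\om$, and the quotient is a complex manifold. A path in $\om$ from a point to its image projects to a loop, which is homotopic to a real analytic one. The lift of this analytic loop extends to a strip $\ga$ with values in $\om$.

Stable manifolds of saddles lie in $J^+$, so Lemma \ref{lem:limit} applies to $\ga$. It gives a non-constant strip in $W^u(p)\cap J^+$. By Theorem \ref{thm:precised} this strip is also contained in a stable manifold, which contradicts Lemma \ref{lem:basic}(iii).

Hence all periodic components are recurrent, and \cite[\S5]{bs2} applies. Siegel disks are excluded by (T1).
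\end{proof}

\subsection{Proof of Lemma \ref{lem:crossing}}\label{subs:crossing}

We assume that $\eta$ is small, and prove the lemma with a loss $O(\eta)$ in the radius. Throughout, $j$ and $M_1$ are large. Write $\la=\la_p(c)$, where $p$ is the saddle of the passage, and let $\dd_\tau$ be the disk of radius $\tau$.

First shrink $r$ by the factor $1-\eta$, and put $c=c_0+r\zeta$. Fix $t$ with $0\leq\re t\leq1$ and $\abs{\im t}\leq w_1$. By Lemma \ref{lem:rigid} the function
$$X(\zeta)=x(\ga_{i,c}(a+t))$$
is holomorphic and uniformly small on $\dd$, and $\abs{X(0)}\asymp\abs{\la_p(c_0)}^{a-e}$. We will prove that
\begin{equation}\label{eq:goal}
\abs{\la^{N-a}X}\leq C_\eta\quad\text{on }\dd_{1-6\eta},
\end{equation}
uniformly in $t$. By \eqref{eq:local} the orbits then stay in the chart until time $N-O_\eta(1)$, and one more application of Lemma \ref{lem:rigid} gives the result.

Let $l\in[0,N-a]$ be the largest integer such that $F=\la^lX$ satisfies $\abs F\leq1$ on $\dd_{1/2}$. Put $u=\log\abs F$. Then $u\lesssim r^{-3}$ on $\dd$.

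\medskip
\noindent\emph{Step 1: the values of $F$ are constrained.} Take $Q$ as in \eqref{eq:EQ} for the rectangle $0\leq\re t\leq1$, $\abs{\im t}\leq w_2$, and let $E=\{\zeta\in\dd,\ c\in E_Q\}$. Let $Z\subset\tor_p$ be the set of classes of $\xi(0)$, where $\psi_p\circ\xi$ ranges over the non-constant strips of width $w_2-w_1$ for $f_{c_0}$. By the Schwarz lemma $Z$ is relatively compact in the union of finitely many of the annuli defined by sectors. Let $Z'$ be a compact neighborhood of $\overline Z$ in this union. These sets do not depend on $\rho$.

Let $\zeta\in E$ with $X(\zeta)\neq0$, and let $m$ be the last time at which $\abs{\la^mX(\zeta)}\leq\rho$. The strip $\ga_{i,c}(a+m+t+\cdot)$ of width $w_2-w_1$ lies in $K_c$. Since $m$ is large, its center is close to $W^u_{\rm loc}(p)$. By compactness and Lemma \ref{lem:basic}(ii), the $x$-coordinate of the center projects close to $Z$. By \eqref{eq:local} this coordinate is $\la^mX(\zeta)e^{O(\rho)}$. So if $\rho$ was chosen small enough, $\la^mX(\zeta)$ projects into a fixed compact subset of the interior of $Z'$.

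\medskip
\noindent\emph{Step 2: a differential inequality.} Let $\alpha_0$ be the common value of $\log\xi(t+1)-\log\xi(t)$ for the sectors at $p$, and let $\alpha(c)$ be the branch of $\log\la$ equal to $\alpha_0$ at $c_0$. On $\tor_p=\cc/(2\pi i\zz+\alpha_0\zz)$, with coordinate $z$, the form $\im(dz/\alpha_0)$ has zero period on our annuli. So it coincides near $Z'$ with $d\chi$, for some smooth function $\chi$ on $\tor_p$. Outside the zeros of $F$ define
$$\Xi=\log F+\frac{\alpha_0-\alpha}{\re\alpha}\,u\ \in\tor_p .$$
This point does not change when $F$ is multiplied by $\la$. By Step 1 it therefore belongs to $Z'$ when $\zeta\in E$. We have $d\Xi=dF/F+O(r\abs{\nabla u}+r\abs u)$, and $\im(dF/\alpha_0F)$ is the image of $du$ under a fixed invertible linear map. Hence there is a constant matrix $A$ such that
$$\abs{\nabla u-A\nabla(\chi\circ\Xi)}\lesssim(\mathbf 1_{E^c}+r)\abs{\nabla u}+r\abs u .$$
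For a small constant $\e$, to be chosen in Step 3, put
$$v=\frac1\e\log(1+\abs F^\e),\qquad\beta=\frac{\abs F^\e}{1+\abs F^\e},\qquad g=\beta\cdot(\chi\circ\Xi).$$
The function $v$ is subharmonic and non-negative, and $\abs g\leq\max\abs\chi$. Both $v$ and $g$ have locally integrable gradients. Moreover $\nabla v=\beta\nabla u$, $\abs{\nabla\beta}\leq\e\abs{\nabla v}$ and $\beta\abs u\leq v+1/\e$. So for $r\leq\e$ and $3/4\leq\tau\leq1$ we have on $\dd_\tau$
\begin{equation}\label{eq:diff}
\abs{\nabla v-A\nabla g}\leq C_0(\mathbf 1_{E^c}+\e)\abs{\nabla v}+B,\qquad B=C_\e\big(1+r\sup_{\dd_\tau}v\big)\geq1,
\end{equation}
where $C_0$ does not depend on $\e$.

\medskip
\noindent\emph{Step 3: the oscillation grows where $E$ is dense.} Let $\omega(z,s)$ be the mean of $\abs{v-\bar v}$ on $D(z,s)$, where $\bar v$ is the mean of $v$ on this disk. We claim that for every $\e'>0$ there are $\e$ and $C$ such that \eqref{eq:diff} has the following consequence. If $D(z,4s)\subset\dd_\tau$ and $E^c$ has density at most $\e$ in $D(z,2s)$, then
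\begin{equation}\label{eq:doubling}
\omega(z,s)\leq\e'\omega(z,4s)+CB.
\end{equation}
Otherwise there are counterexamples with $\e\to0$ and $B/\omega(z,4s)\to0$. Rescale $D(z,s)$ to $\dd$, subtract from $v$ its mean on $\dd_4$, and divide by $\omega(z,4s)$. The resulting subharmonic functions are bounded in $L^1(\dd_4)$. So they are bounded in $W^{1,3/2}(\dd_2)$, and a subsequence converges in $L^1(\dd_2)$. By \eqref{eq:diff} and H\"older's inequality their gradients tend to $0$ as distributions on $\dd_2$. The limit is thus constant, whereas its mean oscillation on $\dd$ is at least $\e'$. This proves the claim. We take for $\e'$ a small absolute constant, specified in Step 4. This fixes $\e$.

\medskip
\noindent\emph{Step 4: the chain argument.} For a small $\e_1$ depending on $\eta$, let $\mathcal J$ be the set of sufficiently large $j$ for which $\theta_j^{\e/20}(c_0)\leq\e_1/j$, where $\theta$ refers to $E_Q$. This set is large by (T3). Assume that $j\in\mathcal J$.

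Call a disk $D(z',s)\subset\dd$ \emph{bad} if $s\geq j^{-2}$ and $E^c$ has density more than $\e$ in it. In the $c$-plane, cover such a disk by the dyadic squares of side in $(rs/2,rs]$ which meet it. The complement of $E_Q$ has density more than $\e/9$ in one of them. Since $c_0$ is a density point, $\mathbb E_j\geq1-\e/20$ on $D(c_0,2^{2-j})$, so this square is contained in $V_j^{\e/20}$. Consequently
\begin{equation}\label{eq:bad}
\sum s^2\lesssim\e_1/j
\end{equation}
for any family of bad disks such that the disks $D(z',3s)$ are disjoint. In particular bad disks are small. Define
$$h(z)=\max\Big(j^{-2},\ \frac{\tau-\eta-\abs z}{100},\ \sup_{D(z',s)\text{ bad}}\Big(s-\frac{\abs{z-z'}}{100}\Big)\Big),\qquad H(z)=\omega(z,h(z)).$$
The function $h$ is $\frac1{100}$-Lipschitz, and $D(z,2h(z))$ is never bad. Covering $D(z,4h(z))$ by boundedly many overlapping disks $D(z',h(z'))$, we see that $\omega(z,4h(z))$ is at most an absolute constant times $\sup_{D(z,4h(z))}H$. So if $\e'$ is small, \eqref{eq:doubling} gives
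\begin{equation}\label{eq:chain}
H(z)\leq\frac12\sup_{D(z,4h(z))}H+CB\qquad\text{for }\abs z\leq\tau-\eta/2.
\end{equation}

For $\tau-\eta\leq\varrho\leq\tau-\eta/2$ let $h^*(\varrho)=\max_{\abs z=\varrho}h(z)$. If $h^*(\varrho)>j^{-2}$, there is a bad disk with $s\geq h^*(\varrho)/2$ such that $\varrho$ lies in the interval of center $\abs{z'}$ and half-length $100s$. Apply the Vitali covering lemma to these intervals. By \eqref{eq:bad} we get $\int h^*d\varrho\lesssim j^{-2}+\e_1/j\lesssim\e_1/j$. By the Cauchy--Schwarz inequality,
$$\int_{\tau-\eta}^{\tau-\eta/2}\frac{d\varrho}{h^*(\varrho)}\gtrsim\frac{\eta^2j}{\e_1}.$$
A step from $z$ to a point of $D(z,4h(z))$ accounts for a bounded part of this integral. So if $\e_1$ is small, more than $3j$ such steps are needed to go from $\dd_{\tau-\eta}$ to the complement of $\dd_{\tau-\eta/2}$. We can thus iterate \eqref{eq:chain} $3j$ times. Since $v\lesssim r^{-3}\lesssim2^{3j}$, we obtain $H\lesssim B$ on $\dd_{\tau-\eta}$.

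On $\dd_{\tau-2\eta}$ we have $h\geq\eta/100$, and $v$ is bounded on $\dd_{1/2}$. Using a chain of overlapping disks starting at the origin, we find that the mean of $v$ on $D(z,h(z))$ is $O_\eta(B)$ for $z\in\dd_{\tau-2\eta}$. By subharmonicity,
$$\sup_{\dd_{\tau-2\eta}}v\leq C_\eta\big(1+r\sup_{\dd_\tau}v\big).$$
Starting from $v\lesssim r^{-3}$ and applying this three times, we conclude that $\abs F\leq C_\eta$ on $\dd_{1-6\eta}$.

\medskip
\noindent\emph{Step 5: conclusion.} If $l=N-a$, this is \eqref{eq:goal}. Otherwise $\sup_{\dd_{1/2}}\abs F\gtrsim1$, and we claim that $\abs{F(0)}$ is bounded below when $j$ and $M_1$ are large. If not, a limit of such functions is a non-constant holomorphic function vanishing at $0$. The area of $\dd\setminus E$ tends to $0$, so by Step 1 all its non-zero values project into $Z'$. This is impossible, because its image contains a neighborhood of $0$ and $Z'\neq\tor_p$.

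Since $\abs{F(0)}\asymp\abs{\la_p(c_0)}^{l+a-e}$, it follows that $N-a-l\leq e-a-l=O_\eta(1)$. So \eqref{eq:goal} holds in this case too. \qed

\end{document}
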